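# Classical algorithms and quantum hardness for the equilibrium Green's functions of impurity models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum impurity model consists of a fixed number of interacting fermionic modes coupled to a large bath of free ones. Its equilibrium Green's function $G(\omega+\mathrm i\eta)$ is the central quantity of dynamical mean-field theory. Static properties of impurity models were recently shown to be computable in classical polynomial time, but the complexity of $G$ has remained open on both the imaginary and the real axis. We give a deterministic algorithm for $G$ that applies to every bath and every interaction. It runs in polynomial time at all Matsubara frequencies, and more generally whenever the resolution $\eta$ is at least the temperature and $|\omega|/\eta$ is at most logarithmic. For larger $|\omega|/\eta$, its cost is exponential only in the square root of this ratio, up to a logarithm. We also prove that computing $G$ is BQP-hard when $|\omega|/\eta$ is polynomially large, even for the spin-symmetric Anderson model with a single orbital. The algorithm rests on a many-body version of the displacement argument that Karnik, Romberg, and Davenport used for the prolate matrix.

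## 1 Introduction

Free fermions can be solved by diagonalizing a one-particle matrix, but this fails once a single orbital carries an interaction. Anderson [1] introduced such a model to describe magnetic atoms in metals, and Wilson [2] developed the numerical renormalization group for problems of this kind. Impurity models are now the core of dynamical mean-field theory [3], which repeatedly asks for the Green's function of an impurity in thermal equilibrium. The bath is produced by an iteration, so little can be assumed about it in advance. This step has been proposed as an application of quantum computers [4].

Bravyi and Gosset [5] began the rigorous study of the complexity of impurity models. Recent work [6, 7] shows that static quantities are classically easy and that evolution out of equilibrium is universal for quantum computation. The equilibrium Green's function lies between these cases. As pointed out in [8], the static algorithms do not cover it on either axis, and its hardness is open.

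We answer both questions. The Green's function is classically easy on the imaginary axis and in a widening region around it, and it is BQP-hard near the real axis. The algorithm takes its main idea from Karnik, Romberg, and Davenport [9]. To count the eigenvalues of the prolate matrix that are far from $0$ and $1$, they passed to a Gram factor that satisfies a low-rank displacement equation with separated spectra. We apply this idea to products of annihilation operators, and conclude that few many-body occupation states matter.

Section 2 defines the models. Section 3 reviews earlier work and states our results. Section 4 proves the displacement bound, Section 5 derives the algorithm, and Section 6 proves hardness. An auxiliary estimate is placed in Appendix A. We do not optimize constants or report numerical experiments.

## 2 Mathematical Preliminaries

### 2.1 Impurity models and their Green's functions

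Let $c_1,\dots,c_n$ be fermionic annihilation operators. The first $m$ modes form the impurity. The number $m$ is fixed, and $C$ denotes constants that depend only on $m$. An impurity model is
$$H=\sum_{p,q}h_{pq}c_p^*c_q+H_{\rm imp},\qquad \|h\|\le1,\quad\|H_{\rm imp}\|\le1,$$
where $h$ is Hermitian and $H_{\rm imp}$ is an even self-adjoint operator on the impurity. In the *Anderson model*, the modes carry spin, $h$ acts identically on both spins, and $H_{\rm imp}=U d_\uparrow^*d_\uparrow d_\downarrow^*d_\downarrow$ for one orbital $d$.

Let $\beta\ge1$, $Z=\operatorname{Tr}e^{-\beta H}$, $\rho=e^{-\beta H}/Z$, and $A(t)=e^{\mathrm itH}Ae^{-\mathrm itH}$. For $z=\omega+\mathrm i\eta$ with $\eta>0$, and $p,q\le m$, the Green's function is
$$G_{pq}(z)=-\mathrm i\int_0^\infty e^{\mathrm izt}\operatorname{Tr}\big(\rho\,\{c_p(t),c_q^*\}\big)\,dt .$$

Throughout, $A$ and $B$ are impurity operators of definite parity and norm at most $1$. With $\mathcal L=[H,\cdot\,]$ and the Hilbert–Schmidt inner product, define
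$$R_{A,B}(z)=-\mathrm i\int_0^\infty e^{\mathrm izt}\operatorname{Tr}(\rho A(t)B)\,dt=\big\langle A^*\rho^{1/2},(z-\mathcal L)^{-1}B\rho^{1/2}\big\rangle .\tag{1}$$
Since $G_{pq}(z)=R_{c_p,c_q^*}(z)-\overline{R_{c_p^*,c_q}(-\bar z)}$, it suffices to compute $R_{A,B}$. By Duhamel's formula, replacing $H$ by $H'$ changes $R_{A,B}(z)$ by at most
$$2(\beta/\eta+1/\eta^2)\,\|H-H'\|.\tag{2}$$

### 2.2 Shells, depths, and words

Diagonalize the bath block of $h$, and exchange particles with holes in its negative modes. Up to an additive constant,
$$H=H_{\rm loc}+\sum_kD_kb_k^*b_k+\sum_{a=1}^{2m}\big(\gamma_ab(v_a)+b(v_a)^*\gamma_a^*\big).\tag{3}$$
Here $D=\operatorname{diag}(D_k)$ satisfies $0\le D\le1$, $b(f)=\sum_k\overline{f[k]}\,b_k$, and $\|v_a\|\le1$. The $\gamma_a$ are odd impurity operators of norm $1$, and $H_{\rm loc}$ is an even one of norm at most $C$. In the analysis we shift $H$ so that its lowest eigenvalue is $0$. We write $P_E$ for its spectral projection onto $[0,E]$.

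Let $J=\lceil\log_2\beta\rceil$. Divide $[0,1]$ into the *shells* $I_0=[0,2^{-J}]$ and $I_j=(2^{-j},2^{1-j}]$ for $1\le j\le J$. For $j\ge1$, let $\nu_j$ be the midpoint of $I_j$, so that its half-width is $\nu_j/3$. Define
$$\mathcal K_{j,k}=\operatorname{span}\{D^l1_{I_j}(D)v_a:\ 0\le l<k,\ a\le2m\},\qquad \mathcal N_{j,k}=\operatorname{Ran}1_{I_j}(D)\ominus\mathcal K_{j,k}.$$
If $j,k\ge1$ and $f\in\mathcal N_{j,k}$, then
$$f\perp v_a\ \text{ for all }a,\qquad (D-\nu_j)f\in\mathcal N_{j,k-1},\qquad\|(D-\nu_j)f\|\le\tfrac13\nu_j\|f\|.\tag{4}$$

A *word* of type $(j_i,k_i)_{i=1}^r$ is a product $X=b(f_1)\cdots b(f_r)$ with $j_i\ge1$, $f_i\in\mathcal N_{j_i,k_i}$, and $\|f_i\|\le1$. We call $k_i$ the *depth* of the $i$th letter. The letters anticommute and have norm at most $1$. Hence deleting a letter cannot decrease $\|X\psi\|$ for any vector $\psi$. Also $XB=\pm BX$.

## 3 Complexity of the Green's Function

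### 3.1 Prior results on static quantities

Bravyi and Gosset [5] used Zolotarev approximation to prove exponential decay of the one-particle occupation numbers of a ground state. They obtained the ground energy in time quasi-polynomial in the inverse error. Jiang, Ju, Parekh, Rayudu, and Zhao [6], and Arunachalam, Bravyi, Chowdhury, Dutt, Gheorghiu, and Li [7], reduced this to polynomial time. They also treated partition functions and equal-time thermal expectations.

### 3.2 Prior results on dynamical quantities

Nonequilibrium Green's functions of time-dependent impurity models are BQP-complete [6]. Time evolution is universal even for time-independent models [7]. Jiang and Ju [11] gave quantum algorithms that prepare $\rho$ and estimate its dynamical properties in time polynomial in $n$, $\beta$, and the inverse error.

The classical guarantees we know come from replacing the bath by a smaller one. On the imaginary axis, $O(\log\beta\log(1/\epsilon))$ poles suffice [12]. Comparable counts hold in real time under analyticity assumptions on the bath [13, 14]. Solving the resulting model exactly takes quasi-polynomial time. For a general bath, the number of modes grows linearly with the evolution time [15], which gives a cost exponential in $1/\eta$.

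### 3.3 New results

For an error $\epsilon\in(0,1)$, put
$$K=\log\frac{2+\beta+1/\eta}{\epsilon}.$$

**Theorem 1.** *For every impurity model, a deterministic classical algorithm computes $G_{pq}(\omega+\mathrm i\eta)$ to additive error $\epsilon$ in time*
$$n^C\exp\left[C\left(K+\sqrt{\frac{K|\omega|}{\eta}}+\frac K{\beta\eta}\right)\right].$$

No gap or smoothness is assumed. The same bound holds for every $R_{A,B}$, and hence for spin and charge susceptibilities. When $|\omega|\le1$ and $\eta\ge1/\beta$, the exponent grows like $\eta^{-1/2}$ instead of $\eta^{-1}$, up to logarithms.

**Corollary 1.** *The following can be computed to error $\epsilon$ in time $\operatorname{poly}(n,\beta,1/\epsilon)$.*

*(a) $G_{pq}(z)$ whenever $\eta\ge c\max\{1/\beta,|\omega|/K\}$, for any fixed $c>0$. This includes all Matsubara frequencies $z=\mathrm i(2k+1)\pi/\beta$, $k\ge0$.*

*(b) The imaginary-time function $\mathcal G_{pq}(\tau)=-\operatorname{Tr}(\rho\,e^{\tau H}c_pe^{-\tau H}c_q^*)$, for $0<\tau<\beta$.*

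Some restriction on $|\omega|/\eta$ is needed unless quantum computation can be simulated efficiently.

**Theorem 2.** *Computing the Green's function of $d_\uparrow$ in the Anderson model to additive error $1/2$ is BQP-hard, where $\beta$ is given in unary. This holds with $h$ real, $0<U\le1$, $|\omega|\le1$, and $\eta=1/\beta$.*

Together with the quantum algorithms of [11], this makes the problem BQP-complete. The Hamiltonian is time independent and has one interacting orbital, and the initial state is its own Gibbs state.

The main estimate behind Theorem 1 is the following.

**Theorem 3.** *Let $X$ be a word of type $(j_i,k_i)_{i=1}^r$. For all $E,\lambda>0$,*
$$\|XP_E\|\le e^{4\lambda E}\prod_{i=1}^r\big(2^{-k_i}+e^{-\lambda\nu_{j_i}}\big).\tag{5}$$
*If $H\psi=E'\psi$, $\|\psi\|=1$, and $E'+3|z|\le E$, then the right side of (5) also bounds $\|X\phi\|$, where $\phi=\eta(z+E'-H)^{-1}B\psi$.*

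The vector $\phi$ is the correction vector used in numerical work [17]. The static consequences of Theorem 3 overlap with [5–7], and we claim no priority for them.

We do not show that the square root in Theorem 1 is optimal, or that the term $K/(\beta\eta)$ is necessary. Our hard instances have polynomially small $U$ and finely tuned baths. We do not claim that such baths arise from a mean-field iteration.

## 4 Proof of the Occupation Bounds (Theorem 3)

### 4.1 Proof overview

The projection onto states in which given modes are all occupied is $X^*X$, where $X$ is the product of their annihilation operators. As in [9], we study the factor $X$. The anticommutation relations give
$$(H+D_k)b_k-b_kH=-\sum_{a=1}^{2m}v_a[k]\,\gamma_a^*.\tag{6}$$
This is a displacement equation whose right side has rank at most $2m$ in the index $k$. On the range of $P_E$, the operator to the right of $b_k$ has spectrum in $[0,E]$, while the one to its left has spectrum in $[D_k,\infty)$. In a product the energies add. The spectra therefore separate even when no single letter has energy above $E$.

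In [9], separation is converted into decay through Zolotarev numbers, following Beckermann and Townsend [10]. Within one dyadic shell, powers of $D-\nu_j$ already give geometric decay, and they can be applied one letter at a time.

### 4.2 The displacement equation for a word

Let $X$ be a word whose depths are all positive, and let $\nu=\sum_i\nu_{j_i}$. By (4) and (6), $[H,b(f_i)]=-b(Df_i)$. Therefore
$$(H+\nu)X-XH=-\sum_{i=1}^r\frac{\nu_{j_i}}3X_i,\tag{7}$$
where $X_i$ is obtained by replacing $f_i$ with $3\nu_{j_i}^{-1}(D-\nu_{j_i})f_i$. By (4), $X_i$ is a word of the same type as $X$, except that $k_i$ is lowered by one.

### 4.3 Proof of Theorem 3

Define a function of the type of $X$ by
$$F(X)=\max\Big\{2^{-\sum_{i\notin S}k_i}:\ S\subset\{1,\dots,r\},\ \sum_{i\in S}\nu_{j_i}\le4E\Big\}.$$
Every admissible $S$ satisfies $1\le e^{4\lambda E}\prod_{i\in S}e^{-\lambda\nu_{j_i}}$, so $F(X)$ is at most the right side of (5). We prove $\|XP_E\|\le F(X)$ and $\|X\phi\|\le F(X)$ by induction on $r+\sum_ik_i$.

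If $\nu\le4E$, then $F(X)=1$, and both claims hold because $\|\phi\|\le1$. If some letter has depth zero, we delete it. This does not increase $F$, so the induction hypothesis applies.

In the remaining case $\nu>4E$, equation (7) holds, and $F(X_i)\le2F(X)$. Multiplying (7) on the right by $P_E$ gives
$$(H+\nu)XP_E=(XP_E)(HP_E)-\sum_i\tfrac13\nu_{j_i}X_iP_E .$$
Since $H+\nu\ge\nu$ and $\|HP_E\|\le E$, it follows that
$$\|XP_E\|\le\frac{2\nu/3}{\nu-E}F(X)\le\frac89F(X).$$
Applying (7) to $\phi$ gives
$$(H+\nu-E'-z)X\phi=-\eta XB\psi-\sum_i\tfrac13\nu_{j_i}X_i\phi .$$
The operator on the left has an inverse of norm at most $1/(\nu-E)\le4/(3\nu)$. Also $\|XB\psi\|\le\|XP_E\|\le F(X)$ and $\eta\le E/3\le\nu/12$. Hence
$$\|X\phi\|\le\frac4{3\nu}\Big(\frac\nu{12}+\frac{2\nu}3\Big)F(X)=F(X).\qquad\square$$

### 4.4 Letters outside the light cone

Theorem 3 allows deep modes of small energy to be occupied. The next lemma shows that an impurity operator has little effect on these modes within a limited time. Related light-cone estimates for bath chains appear in [16].

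**Lemma 1.** *Let $\psi\in\operatorname{Ran}P_E$ be a unit vector and let $0\le t\le T$. If $X$ is a word with $k_i>4T\nu_{j_i}$ for all $i$, then for all $\lambda>0$,*
$$\|Xe^{-\mathrm itH}B\psi\|\le e^{4\lambda E}\prod_i\big(2^{1-k_i/2}+e^{-\lambda\nu_{j_i}}\big).$$

*Proof.* Let $Q_i$ project onto $\mathcal N_{j_i,\lceil k_i/2\rceil}$, and put $f_i(s)=e^{\mathrm i(t-s)Q_iDQ_i}f_i$. This vector stays in the range of $Q_i$, so it is orthogonal to every $v_a$. For $S\subset\{1,\dots,r\}$, set
$$y_S(s)=e^{\mathrm isH}\Big(\prod_{i\in S}b(f_i(s))\Big)e^{-\mathrm isH}B\psi,\qquad\ell_i(s)=\|(1-Q_i)Df_i(s)\| .$$
By (6), differentiating in $s$ replaces one letter at a time by $-\mathrm i\,b((1-Q_i)Df_i(s))$. Thus
$$\|y_S'(s)\|\le\sum_{i\in S}\ell_i(s)\|y_{S\setminus\{i\}}(s)\| .$$
Theorem 3 gives $\|y_S(0)\|\le e^{4\lambda E}\prod_{i\in S}w_i$, where $w_i=2^{-k_i/2}+e^{-\lambda\nu_{j_i}}$. Induction on $|S|$ then gives
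$$\|y_S(s)\|\le e^{4\lambda E}\prod_{i\in S}\Big(w_i+\int_0^s\ell_i\Big).$$

To bound the integral, drop the index $i$, write $\nu=\nu_j$, and let $q=\lfloor k/2\rfloor$. By (4), the operator $(1-Q)DQ$ has norm at most $\nu/3$, and it annihilates $(Q(D-\nu)Q)^lf$ for $l<q$. Taylor's theorem gives $\ell(s)\le\frac\nu3\,((t-s)\nu/3)^q/q!$. Since $q+1\ge k/2>2T\nu$,
$$\int_0^t\ell\le\frac{(T\nu/3)^{q+1}}{(q+1)!}\le\Big(\frac{T\nu}{q+1}\Big)^{q+1}\le2^{-k/2}.$$
Taking $S=\{1,\dots,r\}$ and $s=t$ proves the lemma. $\square$

## 5 Proof of the Running Time Bounds (Theorem 1 and Corollary 1)

We shorten the bath, select a set of occupation states, and diagonalize $H$ on their span. For a large constant $C_0$, put
$$\kappa=C_0K,\qquad\delta=e^{-\kappa},\qquad T=\kappa/\eta,\qquad\Lambda=\kappa+T/\beta .$$
Until $C_0$ is fixed in Section 5.3, the constants $C$ do not depend on it. We call a quantity *negligible* if it is at most $C(\kappa e^K)^C\delta^{1/2}$.

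### 5.1 Shortening the bath and bounding the thermal energy

**Lemma 2.** *At the cost of a negligible change in $R_{A,B}(z)$, the bath in (3) can be replaced by its compression to a subspace in which each shell $I_j$ has at most $C(T|I_j|+\kappa)$ modes.*

This is proved in Appendix A. From now on $H$ denotes the shortened model, so $\|H\|\le C(\kappa e^K)^2$.

Choose orthonormal bases of the spaces $\mathcal N_{j,k}\ominus\mathcal N_{j,k+1}$, each of which has dimension at most $2m$. We use these vectors as bath modes. Each mode $s$ then has a shell $j_s$ and a depth $k_s$. For a set $S$ of modes, $b_S$ is the product of their annihilation operators.

The shell $I_0$ has at most $C\Lambda$ modes. The numbers $\beta\nu_j$ form a geometric sequence bounded below by $3/4$, and $J\le C\kappa$. Therefore
$$\sum_{s:\,j_s\ge1}\big(2^{-k_s/2}+e^{-\beta\nu_{j_s}/8}\big)\le CJ+C\sum_{j\ge1}(T\nu_j+\kappa)e^{-\beta\nu_j/8}\le C\Lambda .\tag{8}$$

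If an occupation basis vector $x$ has occupied set $S$ outside $I_0$, then $\|P_Ex\|\le\|b_SP_E\|$. We square this, apply (5) with $\lambda=\beta/16$, and sum over $x$ using (8). The result is
$$\operatorname{Tr}P_E\le e^{C\Lambda+\beta E/2}.$$
Since $Z\ge1$, the choice $E_1=C\Lambda/\beta$ with a sufficiently large $C$ gives
$$\operatorname{Tr}\rho(1-P_{E_1})\le\int_{E_1}^\infty\beta e^{-\beta E}\operatorname{Tr}P_E\,dE\le\delta^2.\tag{9}$$

### 5.2 Selecting the occupation states

**Lemma 3.** *Let $\mathcal M$ be a set of modes with weights $w_s\in(0,1]$ of sum at most $\Sigma$. Write $w_S=\prod_{s\in S}w_s$, and let $M\ge1$. Keep the sets $S\subset\mathcal M$ with $w_S\ge\theta:=\delta^2M^{-2}e^{-\Sigma}$, and let $\Pi$ project onto the states whose occupied set within $\mathcal M$ is kept. Then at most $M^2e^{2\Sigma}\delta^{-2}$ sets are kept. If $\|b_S\psi\|\le Mw_S$ for all $S\subset\mathcal M$, then $\|(1-\Pi)\psi\|\le\delta$.*

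*Proof.* We have $\sum_Sw_S=\prod_s(1+w_s)\le e^\Sigma$. Hence at most $e^\Sigma/\theta$ sets are kept, and
$$\|(1-\Pi)\psi\|^2\le\sum_{w_S<\theta}\|b_S\psi\|^2\le M^2\theta e^\Sigma=\delta^2.\qquad\square$$

In Theorem 3 and Lemma 1, any factor exceeding $1$ in the product can be replaced by $1$, by deleting its letter. We cap all weights in this way. The kept sets are then closed under taking subsets, so a depth-first search lists them efficiently.

Call a mode with $j_s\ge1$ *inner* if $k_s\le4T\nu_{j_s}$, and *outer* otherwise. We apply Lemma 3 to each class.

For the inner modes, let $E_2=E_1+3|z|$ and $\lambda=\sqrt{T/E_2}$. We use the weights $2^{-k_s}+e^{-\lambda\nu_{j_s}}$ and $M=e^{4\sqrt{TE_2}}$. The weights sum to at most
$$C\sum_{j\ge1}\big(1+T\nu_je^{-\lambda\nu_j}\big)\le C\big(\kappa+\sqrt{TE_2}\big).$$
For the outer modes, we use the weights $2^{1-k_s/2}+e^{-\beta\nu_{j_s}}$ and $M=e^{4\beta E_1}$. By (8), these sum to at most $C\Lambda$.

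Let $\Pi=\Pi_{\rm in}\Pi_{\rm out}$ be the product of the two projections. It places no restriction on the impurity or on $I_0$, and it commutes with $A$ and $B$. Since $TE_2\le C(\Lambda^2+\kappa|\omega|/\eta)$,
$$\log\operatorname{rank}\Pi\le C\big(\Lambda+\sqrt{\kappa|\omega|/\eta}\big).\tag{10}$$

Let $\psi$ be a unit eigenvector of energy $E'\le E_1$, and let $\phi$ be its correction vector. We claim that
$$\|(1-\Pi)P_{E_1}\|\le2\delta,\qquad\|(1-\Pi)\phi\|\le3\delta.\tag{11}$$
Theorem 3 with $E=E_2$ bounds the contribution of $\Pi_{\rm in}$ to each norm by $\delta$. Lemma 1 with $t=0$ and $B=1$ bounds the contribution of $\Pi_{\rm out}$ to the first by $\delta$. For the second, write
$$\phi=-\mathrm i\eta\int_0^\infty e^{\mathrm it(z+E')}e^{-\mathrm itH}B\psi\,dt .$$
Lemma 1 applies for $t\le T$, so $\|(1-\Pi_{\rm out})\phi\|\le\delta+e^{-\eta T}=2\delta$. This proves (11).

### 5.3 Proof of Theorem 1

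Let $\widetilde H=\Pi H\Pi$, acting on $\operatorname{Ran}\Pi$, and define $\widetilde Z$, $\widetilde\rho$, and $\widetilde{\mathcal L}$ from it. The algorithm returns (1) for $\widetilde H$.

We first compare the Gibbs states. Let $\psi_a$ be an eigenbasis of $H$, with energies $E_a'$ and Gibbs weights $p_a$. Suppose $E_a'\le E_1$. By (11), the normalization of $\Pi\psi_a$ is within $4\delta$ of $\psi_a$, so its mean energy is at most $E_a'+8\delta\|H\|$. Jensen's inequality gives
$$\langle\Pi\psi_a,e^{-\beta\widetilde H/2}\Pi\psi_a\rangle\ge(1-4\delta^2)\,e^{-\beta E_a'/2-4\beta\delta\|H\|}.$$
The min–max principle gives $\widetilde Z\le Z$. Summing over $a$ and using (9), we obtain
$$\operatorname{Tr}\rho^{1/2}\widetilde\rho^{1/2}\ge(1-\delta^2)(1-4\delta^2)e^{-4\beta\delta\|H\|}.$$
Hence $\|\rho^{1/2}-\widetilde\rho^{1/2}\|_2$ is negligible, where $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

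Next we compare the resolvents. Set
$$Y=(z-\mathcal L)^{-1}B\rho^{1/2}P_{E_1}=\eta^{-1}\sum_{E_a'\le E_1}\sqrt{p_a}\,\phi_a\psi_a^* .$$
By (9), $Y$ is within $\delta/\eta$ of $(z-\mathcal L)^{-1}B\rho^{1/2}$. By (11), $\|Y-\Pi Y\Pi\|_2\le5\delta/\eta$. Moreover,
$$(z-\widetilde{\mathcal L})(\Pi Y\Pi)=B\widetilde\rho^{1/2}+B\,\Pi(\rho^{1/2}P_{E_1}-\widetilde\rho^{1/2})\Pi+\Pi\,\mathcal L(Y-\Pi Y\Pi)\,\Pi .$$
The last two terms are negligible, and $\|(z-\widetilde{\mathcal L})^{-1}\|\le1/\eta$. Both sides of the inner product in (1) therefore change negligibly. We now fix $C_0$ so that the total error is at most $e^{-K}/4\le\epsilon/4$.

It remains to count operations. By (2), we may first round $D$ and the $v_a$ to $O(\kappa+\log n)$ bits. The spaces $\mathcal K_{j,k}$ are then found by exact rational linear algebra. The thresholds in Lemma 3 need only be tested approximately, since keeping extra sets preserves (11). Finally, by (2), it suffices to form and diagonalize $\widetilde H$ with $O(\kappa+\log\operatorname{rank}\Pi)$ bits of accuracy. The total time is polynomial in $n$, $e^K$, and $\operatorname{rank}\Pi$. The theorem follows from (10). $\square$

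### 5.4 Proof of Corollary 1

Under the assumption in (a), the exponent in Theorem 1 is $O(K)$, and $K=O(\log(2\beta/\epsilon))$.

For (b), let $\omega_k=(2k+1)\pi/\beta$. The coefficient $\int_0^\beta e^{\mathrm i\omega_k\tau}\mathcal G_{pq}(\tau)\,d\tau$ equals $G_{pq}(\mathrm i\omega_k)$ for $k\ge0$, and $\overline{G_{qp}(-\mathrm i\omega_k)}$ for $k<0$. The constant function $-\delta_{pq}/2$ has coefficients $\delta_{pq}/(\mathrm i\omega_k)$. Since $\|[H,c_p]\|\le3$, integration by parts gives
$$|G_{pq}(\mathrm i\eta)-\delta_{pq}/(\mathrm i\eta)|\le6/\eta^2 .$$
Thus $O(\beta/\epsilon)$ terms of the Fourier series of $\mathcal G_{pq}+\delta_{pq}/2$ give error at most $\epsilon/2$. We compute each coefficient to error $\epsilon^2/C$ using (a). $\square$

## 6 Proof of Hardness (Theorem 2)

For weak interaction, only collisions that conserve the free energy levels' sum are effective. We choose the levels so that one added electron creates holes in the Fermi sea and then permutes their spins according to a circuit. Designing resonances in this way has a precedent in work on the nonlinear Schrödinger equation [20]. The cyclic clock below follows Janzing and Wocjan [19]. The notation of Sections 4 and 5 is not used here.

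### 6.1 From a circuit to a linear system

We use the universality of the exchange interaction [18], combined with the Solovay–Kitaev theorem, in the following form. Encode a qubit in the total-spin-zero space of four spins, with $|0\rangle$ a product of two singlets. Every circuit can be converted into a product $V$ of gates $e^{\mathrm i\theta\tau}$, where $\tau$ swaps two spins. On the code space, $V$ agrees with the circuit up to a global phase and error $\delta$. The conversion takes time polynomial in the circuit size and $\log(1/\delta)$.

Fix an instance of a BQP problem. Below, "polynomial" refers to its length, and $\delta$ is exponentially small in that length. Use spins $0,\dots,r$, where $r\ge6$ is even and $r-2$ is four times the number of qubits. Let $\xi$ be the real vector with spin $1$ up and with singlets on
$$(2,3),\ (4,5),\ \dots,\ (r-2,r-1),\ (r,0).$$

Swapping the first two spins of an encoded qubit acts as $-1$ on $|0\rangle$ and as $+1$ on $|1\rangle$. Amplify the circuit, and apply $V$, then this swap on the output qubit, then $V^{-1}$. We obtain gates $U_1,\dots,U_L$, with $L\ge3$, such that
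$$U_L\cdots U_1\xi=\varsigma\xi+O(\delta),$$
where $\varsigma=\pm1$ is the answer. By splitting each exchange gate in two, we may assume that all angles lie in $[\pi/8,3\pi/8]+\frac\pi2\mathbb Z$.

For spin vectors $(\chi_t)_{t\in\mathbb Z/L}$, define
$$(M\chi)_t=(2+1_{t=0})\chi_t-U_t\chi_{t-1}-U_{t+1}^*\chi_{t+1}.$$
For $0\le t<L$, take
$$\chi_t=\mu\Big(1-\frac{(1-\varsigma)t}L\Big)U_t\cdots U_1\xi,\qquad\mu=\begin{cases}1,&\varsigma=1,\\ L/(L+4),&\varsigma=-1.\end{cases}\tag{12}$$
Substitution shows that, up to $O(\delta)$, $M\chi$ equals $\xi$ at $t=0$ and vanishes elsewhere.

Separate real and imaginary parts. Then $M$ becomes a real symmetric block matrix on a graph with $2L$ vertices and degree at most $4$. Its diagonal blocks are scalars. Each edge block is $u\tau$, where $\tau$ permutes the spins and $u$ is real with $1/3\le|u|\le1$. Let $o$ be the vertex for the real part at $t=0$.

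### 6.2 The Hamiltonian and its resonances

Take $N$ levels, with operators $a_{i\uparrow},a_{i\downarrow}$, occupation numbers $n_i=n_{i\uparrow}+n_{i\downarrow}$, and nonzero integer energies $\varepsilon_i$. Put $d_\sigma=N^{-1/2}\sum_ia_{i\sigma}$ and
$$H=H_0+gW,\qquad H_0=\sum_i\varepsilon_in_i,\qquad W=\sum_ix_in_i+N^2d_\uparrow^*d_\uparrow d_\downarrow^*d_\downarrow .$$
This is an Anderson model. The operator $H_0$ has a unique ground state $\Omega$, and we shift it so that $H_0\Omega=0$.

Define $s_{ij}=a_{i\downarrow}a_{j\uparrow}+a_{j\downarrow}a_{i\uparrow}$ for $i\ne j$, and $s_{ii}=a_{i\downarrow}a_{i\uparrow}$. The interaction in $W$ equals $\sum_{k\le l}\sum_{i\le j}s_{kl}^*s_{ij}$. For $i\neq j$, the operator $s_{ij}^*$ creates a singlet of norm $\sqrt2$ on two empty levels. It also satisfies
$$s_{ij}^*a_{j\sigma}^*=-a_{i\sigma}^*a_{j\uparrow}^*a_{j\downarrow}^* .\tag{13}$$
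Thus, when $i$ is empty and $j$ is singly occupied, $s_{ij}^*$ fills $j$ and transfers its spin to $i$. The operator $s_{ij}$ reverses this.

There are three kinds of levels. *Sea* levels have negative energy, while *dump* and *clock* levels have positive energy. A *configuration* $y$ lists the occupations of the sea and dump levels, minus their values in $\Omega$. In Section 6.3 we construct a polynomial-size list $\mathcal Y\ni0$ of configurations, each with coordinate sum zero and $\|y\|_1\le2r$. Two configurations are *adjacent* if $y'=y-\mathbf 1_j+\mathbf 1_l$ with $j\ne l$.

Choose the sea and dump energies so that $\varepsilon\cdot w\ne0$ for every nonzero vector $w$ of the form
$$\mathbf 1_i+\mathbf 1_j-\mathbf 1_k-\mathbf 1_l\qquad\text{or}\qquad y'-y+\mathbf 1_j-\mathbf 1_l\quad(y,y'\in\mathcal Y).\tag{14}$$
We can do this one coordinate at a time, since each $w$ excludes at most one value at its last nonzero coordinate. The largest magnitude $\varepsilon_*$ is then polynomial.

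Set $E=9r\varepsilon_*$. For each $y\in\mathcal Y$, add a clock level, also called $y$, with energy $E-\varepsilon\cdot y$. Only clock levels have $x_i\ne0$. Let $\mathcal H_y$ consist of the states with configuration $y$, a single clock electron in level $y$, and total spin $S=S_z=1/2$.

Let $P$ project onto $\ker(H_0-E)$, which contains every $\mathcal H_y$. Put
$$\widehat W=P\big(W-\langle\Omega,W\Omega\rangle\big)P .$$

**Lemma 4.** *The space $\bigoplus_y\mathcal H_y$ is invariant under $\widehat W$. The diagonal block on $\mathcal H_y$ is $x_y$ plus a known scalar. The block from $y$ to an adjacent $y'=y-\mathbf 1_j+\mathbf 1_l\in\mathcal Y$ is $s_{y'l}^*s_{yj}$. All other blocks vanish.*

*Proof.* Only terms $s_{kl}^*s_{ij}$ with $\varepsilon_i+\varepsilon_j=\varepsilon_k+\varepsilon_l$ survive the projection. Each level energy is within $2r\varepsilon_*$ of $0$ or $E$, so the two pairs contain equally many clock levels. On $\mathcal H_y$ this number is $0$ or $1$. If it is $0$, then (14) forces the pairs to coincide. If it is $1$, the pairs are $\{y,j\}$ and $\{y',l\}$, and (14) forces $y'=y-\mathbf 1_j+\mathbf 1_l$.

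The terms with equal pairs sum to
$$\sum_{i\le j}s_{ij}^*s_{ij}=N_\uparrow N_\downarrow+N_\uparrow-S^+S^--\sum_in_{i\uparrow}n_{i\downarrow},$$
where $N_\sigma$ counts electrons of spin $\sigma$ and $S^\pm$ are the total spin ladder operators. This is a scalar on $\mathcal H_y$. $\square$

In particular, the parameters $x_y$ let us assign any real scalar to each diagonal block.

### 6.3 Constructing the list of configurations

Each sea level belongs to one of $r$ *slots*, and there are $r/2$ dump levels. For each vertex $v$ of the graph and each slot $k$, introduce a sea level $(v,k)$. The configuration of $v$ has one hole in each of these $r$ levels, and all dump levels full. In configurations with $r$ holes, the clock electron is spin $0$ and the hole in slot $k$ is spin $k$.

**The initial path.** Let $y_0=0$. For $1\le k\le r$, obtain $y_k$ from $y_{k-1}$ by moving an electron from $(o,k)$ to dump level $\lceil k/2\rceil$. Then $y_r$ is the configuration of $o$.

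By (13), step $k$ transfers the old clock spin to slot $k$. For odd $k$, it also creates a singlet on the new clock level and the dump level. For even $k$, it transfers the dump spin to the new clock level. The block is therefore $t_kI_k$, where $I_k$ is an isometry, $t_k=\sqrt2$ for odd $k$, and $t_k=1$ for even $k$. Put
$$\xi_0=\pm a_{y_0\uparrow}^*\Omega,\qquad\xi_k=-I_k\xi_{k-1}.$$
Following the spins through these steps shows that $\xi_r=\xi$ for one choice of the sign.

**The edge paths.** By (13), moving the hole in slot $k$ to a full sea level of the same slot swaps spins $0$ and $k$. This holds up to a computable sign that does not depend on the spins.

For an edge from $v$ to $w$ with block $u\tau$, choose slots $k_1,\dots,k_R$, with $2r\le R=O(r)$, such that:

- the first $r$ entries list all slots, and so do the last $r$;
- consecutive entries differ;
- $(0\,k_R)\cdots(0\,k_1)=\tau$;
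- the end slots $k_1$ (at $v$) and $k_R$ (at $w$) lie in $\{1,2,3,4\}$, and edges that meet at a vertex have different end slots there.

Such a choice exists. First fix the two end lists. Every permutation is a product of $O(r)$ swaps $(0\,k)$, so we can fill in the middle. Then separate equal neighbors by inserting $a,b,a,b,a,b$, whose swaps multiply to the identity.

Starting from $v$, step $i$ moves the hole in slot $k_i$ to a new sea level private to this edge. The last $r$ steps move it to $(w,k_i)$ instead. Let $\mathcal Y$ consist of the configurations on all the edge paths and on the initial path.

**There are no other adjacencies.** Two configurations with $r$ holes are adjacent exactly when they differ in one slot. Nonconsecutive configurations on one edge path differ in at least two slots, and distinct vertices differ in all slots.

An interior configuration of an edge path can be adjacent to one off that path only if it has exactly one private hole. The two would then be neighbors of the same vertex through the same end slot, which we excluded.

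Finally, $y_k$ has $k$ holes. The only other possibility is thus an $r$-hole configuration containing the holes of $y_{r-1}$. Since slot $r$ is never an end slot, this configuration is $y_r$.

### 6.4 An approximate solution

We choose the diagonal blocks and construct a vector $\Phi$ of polynomial norm such that
$$\widehat W\Phi=\xi_0+O(\delta),\qquad\langle\xi_0,\Phi\rangle=\mu+\sum_{k=1}^rt_k^{-1}.\tag{15}$$
At the vertices, let $\Phi$ be given by the real and imaginary parts of (12).

On an edge path, identify successive spaces using the negatives of the blocks joining them. The off-diagonal entries become $-1$, and the total identification from $v$ to $w$ is $\pm\tau$. Let $p=\mp1/u$, and give the $R-1$ interior configurations the diagonal entries $1,2,\dots,2,1+p$. If $\varphi_0$ and $\varphi_R$ are the end values in this identification, the interior equations are solved by
$$\varphi_i=(R-1-i)\varphi_0+(\varphi_0+\varphi_R)/p,\qquad 1\le i\le R-1.$$
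The path contributes $-\varphi_1$ to the equation at $v$, and $-\varphi_{R-1}$ to the equation at $w$. These contributions reproduce the block $u\tau$ and its adjoint, together with known scalar diagonal terms. We choose the vertex diagonals to cancel those terms and supply the diagonal of $M$.

On the initial path, give $y_k$ the diagonal entry $t_k+t_{k+1}$ for $k<r$, with $t_0=0$. Add $t_r$ to the diagonal at $o$, and set
$$\Phi_{y_k}=\Big(\mu+\sum_{l>k}t_l^{-1}\Big)\xi_k .$$
This agrees with (12) at $o$. The path contributes $\xi_0$ at $y_0$, zero in its interior, and $-\xi$ at $o$. The last contribution cancels $(M\chi)_o$, which proves (15). All the $x_y$ are polynomially bounded and can be computed without knowing $\varsigma$.

### 6.5 Proof of Theorem 2

Let $\Gamma$ be a sufficiently large polynomial bound on $\|W\|$, $\|\Phi\|$, $N$, $L$, and $2E$. Put
$$\alpha=\Gamma^{-4},\qquad g=\Gamma^{-13},\qquad z=E+\mathrm ig\alpha,\qquad\beta=\Gamma^{17}.$$
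Since $H_0$ has gap at least $1$, $H$ has gap at least $1/2$. Its ground state is $\Omega+O(g\Gamma)$, and its ground energy is $E_0=g\langle\Omega,W\Omega\rangle+O(g^2\Gamma^2)$. The Gibbs state is within $2\cdot4^Ne^{-\beta/2}$ of the ground state in trace norm.

Let $W'=W-E_0/g$ and $\mathcal R=g(z-H+E_0)^{-1}$. Then $\|\mathcal R\|\le1/\alpha$ and
$$(z-H_0)\mathcal R=g(1+W'\mathcal R).$$
Because $H_0$ has integer spectrum, this gives $\|(1-P)\mathcal R\|=O(g\Gamma/\alpha)$. Applying $P$ instead gives
$$(\mathrm i\alpha-PW'P)P\mathcal R=P+PW'(1-P)\mathcal R .$$
Consequently,
$$\mathcal R=(\mathrm i\alpha-\widehat W)^{-1}P+O(g\Gamma^2/\alpha^2).$$

In the ground state, the electron-removal part of $G(z)$ is at most $\|(z+H-E_0)^{-1}\|\le1$. The only level of energy $E$ is $y_0$, so $Pd_\uparrow^*\Omega=\pm N^{-1/2}\xi_0$. Hence
$$gN\,G(z)=\langle\xi_0,(\mathrm i\alpha-\widehat W)^{-1}\xi_0\rangle+O(\Gamma^{-2}).$$
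Now substitute $\xi_0=\widehat W\Phi+O(\delta)$. Since $|x^2/(\mathrm i\alpha-x)+x|\le\alpha$ for real $x$, equation (15) gives
$$gN\,G(z)=-\mu-\sum_{k=1}^rt_k^{-1}+O(\Gamma^{-2}).$$
The two possible values of $\mu$ differ by $4/(L+4)$, which is much larger than $\Gamma^{-2}$.

Finally, divide $H$ and $z$ by $\Gamma$, and multiply $\beta$ by $\Gamma$. This achieves the required normalization, keeps $\eta=1/\beta$, and multiplies $G$ by $\Gamma$. A real orthogonal change of basis makes $d$ the first orbital. By (2), the entries can be rounded to polynomially many bits. An estimate of $G$ to within $1/2$ therefore determines $\varsigma$. $\square$

## A Polynomial approximation of the bath (Lemma 2)

The argument combines moment matching, as in [15], with a perturbation estimate of the kind proved in [13, 21]. We give the details because we need the estimate for the coupled Gibbs state.

Let $k_j=\lceil2T|I_j|+\log_2(20/\delta)\rceil$, and let $D'$ be the compression of $D$ to $\bigoplus_j\mathcal K_{j,k_j}$. This space contains the $v_a$. Its $j$th summand has dimension at most $2mk_j$, and the spectrum of $D'$ on that summand lies in $I_j$. The moments $\langle v_a,D^l1_{I_j}(D)v_{a'}\rangle$ with $l<k_j$ are unchanged.

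**The bath correlations.** For $0\le\operatorname{Re}\zeta\le\beta$ and $|\operatorname{Im}\zeta|\le T$, put
$$g_\zeta(x)=\frac{e^{-\zeta x}}{1+e^{-\beta x}},\qquad\Delta_{aa'}(\zeta)=\langle v_a,g_\zeta(D)v_{a'}\rangle ,$$
and define $\Delta'$ from $D'$ in the same way.

Consider the disc of radius $|I_j|$ about the midpoint of $I_j$. For $j\ge1$ it lies in $\operatorname{Re}x\ge1/(4\beta)$. For $j=0$ it lies in $\operatorname{Re}x\ge-1/(2\beta)$, $|\operatorname{Im}x|\le1/\beta$. In both cases $g_\zeta$ is analytic on the disc and bounded by $5e^{T|I_j|}$. Its Taylor polynomial of degree less than $k_j$ therefore has error at most $10e^{T|I_j|}2^{-k_j}\le\delta/2$ on $I_j$. Since the moments agree,
$$|\Delta_{aa'}(\zeta)-\Delta'_{aa'}(\zeta)|\le\delta .$$

**The impurity correlations.** Couple the impurity to both baths, multiplying the two couplings by $\sqrt{1-\theta}$ and $\sqrt\theta$. Call the Hamiltonian $H_\theta$ and its partition function $Z_\theta$. For $0\le t\le T$, set
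$$F_\theta=\operatorname{Tr}\big(e^{-\beta H_\theta}e^{\mathrm itH_\theta}Ae^{-\mathrm itH_\theta}B\big).$$

Expand the three exponentials in Dyson series in the couplings. The vertices lie on a contour of length at most $\beta+2T$. The series are entire, because the space is finite dimensional. By Wick's theorem, the baths enter only through pair contractions. Each contraction is an entry of $(1-\theta)\Delta+\theta\Delta'$, evaluated at a point of the rectangle above.

Differentiating in $\theta$ replaces one contraction by the corresponding entry of $\Delta'-\Delta$. Fix the two ends of that contraction and sum over all other vertices. Those vertices are even operators, so they do not affect the sign of the chosen contraction. Up to sign, the sum is the trace defining $F_\theta$ with operators $\gamma_a$ and $\gamma_{a'}^*$ inserted at the two ends. Hölder's inequality for Schatten norms bounds this trace by $Z_\theta$. Hence
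$$|\partial_\theta F_\theta|\le4m^2(\beta+2T)^2\delta\,Z_\theta .$$

The same bound holds for $\partial_\theta Z_\theta$, and $|F_\theta|\le Z_\theta$. Thus $F_\theta/Z_\theta$ changes by at most $8m^2(\beta+2T)^2\delta$ between $\theta=0$ and $\theta=1$. These endpoints are the original and shortened models. Integrating in (1), we find that $R_{A,B}(z)$ changes by at most
$$\eta^{-1}\big(8m^2(\beta+2T)^2\delta+2e^{-\eta T}\big),$$
which is negligible. $\square$
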